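\documentclass[12pt]{amsart}
\usepackage{mathptmx}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\def\RR{{\mathbb R}}
\def\cA{{\mathcal A}}
\def\bL{{\mathbf L}}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\grad}{grad}
\DeclareMathOperator{\MA}{MA}
\let\epsilon=\varepsilon
\let\phi=\varphi

\begin{document}

\title{Convex bodies with two constant projection functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $K$ be a convex body in $\RR^n$, $n\ge4$, whose $i$-th and $j$-th
projection functions are constant, $i<j$. Nakajima's problem asks
whether $K$ is a ball. For smooth bodies Howard and Hug answered it
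affirmatively, except for the pairs $(n-2,n-1)$ and $(1,n-1)$. We
settle the first of these two cases for bodies of class $C^4_+$. For
arbitrary convex bodies we settle all non-exceptional pairs that had
remained open, and also the pair $(2,3)$ in $\RR^4$. The proofs are
based on equations between exterior powers of linear maps. The pair $(1,n-1)$ stays open.
\end{abstract}

\maketitle

\section{Introduction}

Let $K$ be a convex body in $\RR^n$, $n\ge4$, and set $m=n-1$. For
$t=1,\dots,m$ the \emph{projection function} $\pi_t(K)$ assigns to
each $t$-dimensional subspace the volume of the orthogonal projection
of $K$ to it. Thus $\pi_1$ is the width and $\pi_m$ the brightness. A
single constant projection function does not force $K$ to be a ball
\cite{Fi}. Nakajima's problem, in its general form, asks whether two
of them do (see \cite[Chapter 3]{Ga} and \cite{HH1}). In $\RR^3$ the
answer is yes, by Nakajima \cite{Na} for smooth bodies and by Howard
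\cite{Ho} in general.

Howard and Hug \cite{HH1} translate the constancy of $\pi_t(K)$ into
the equation
\begin{equation}\label{secant}
\bigwedge^t H+\bigwedge^t H^-=2a\cdot\id,
\end{equation}
where the $m\times m$ matrices $H$ and $H^-$ are the Hessians of the
support function at antipodal points. So one has a secant through
$a\cdot\id$ of the variety $X_t$ of $t$-th exterior powers, studied by
Bruns and Conca \cite{BC}. For three values of $t$ this variety fills
its ambient space: (i) $t=1$, (ii) $t=m-1$, and (iii) $t=m$. The
undecided cases of the problem all involve these values.

For bodies of class $C^2_+$ the problem is solved in \cite{HH1},
except for the pairs $(1,n-1)$ and $(n-2,n-1)$. For arbitrary bodies
Hug \cite{Hu} has solved it if $j\le n-2$ and $(i,j)\neq(1,n-2)$, and
\cite{HH2} covers $(1,n-2)$ for $n=4,5$. To our knowledge, no pair
with $j=n-1$ has been decided for arbitrary bodies, and $(n-2,n-1)$
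has been open even for real analytic ones. Our main result is the
following.

\begin{theorem}\label{main}
Let $n\ge4$, $1\le i<j\le n-1$ and $(i,j)\ne(1,n-1)$. Let
$K\subset\RR^n$ be a convex body for which $\pi_i(K)$ and $\pi_j(K)$
are constant. If $n\ge5$ and $(i,j)=(n-2,n-1)$, suppose that $K$ is of
class $C^4_+$. Then $K$ is a ball.
\end{theorem}

The theorem falls short of a complete solution in two respects. It
says nothing about $(1,n-1)$, and it needs regularity for $(n-2,n-1)$
if $n\ge5$. In the cases in which it needs no regularity, the ball can
be replaced by any centrally symmetric body of class $C^\infty_+$
(Theorem \ref{general}).

As in \cite{BC}, we view $\bigwedge^t$ as the
power map of the algebra $\bigwedge V^*\otimes\bigwedge V^*$, in which
limits of $t$-th powers are products of lower powers with decomposable
elements. For $2\le t\le m-2$ each secant \eqref{secant} lies in a
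plane spanned by the identity and such a limit (Section
\ref{Secants}). The Hessian of a convex function may be unbounded, but
the linear coordinates of $\bigwedge^tH$ in this plane are bounded.
They define a closed form to which every $C^1$ function can be applied
(Section \ref{Hessian}). This replaces the continuity of $H$, and
together with separate arguments for the special values it gives the
results on arbitrary bodies (Section \ref{Arbitrary}).

The pair $(n-2,n-1)$ is treated in Section \ref{Top}. There the
eigenvalues of $H$ and $H^-$ form points on a hyperbola that moves in
a pencil, and we apply a maximum principle to an exposed point of the
set that they sweep out.

\medskip

\noindent\emph{Conventions.}\enspace Convex bodies have interior
points. A body is of class $C^k_+$ if its support function is $C^k$
outside the origin and its Hessian at $u\neq0$ is positive definite on
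$u^\perp$. By $K_0=-K_0$ we denote a body of class $C^\infty_+$, and
by $h$, $h^-$, $h_0$ the support functions of $K$, $-K$, $K_0$. Our
reference for mixed volumes $V(\cdots)$ and mixed area measures
$S(\cdots)$ is Schneider \cite{Sch}.

Let $V$ be a real vector space of dimension $m$ with a scalar product
$g$, by which we identify bilinear forms and endomorphisms. The
algebra $\cA=\bigwedge V^*\otimes\bigwedge V^*$ has the product
$(\alpha\otimes\beta)(\alpha'\otimes\beta')=
(\alpha\wedge\alpha')\otimes(\beta\wedge\beta')$. Its subalgebra
$\bigoplus_t\cA^{t,t}$ is commutative, and $H^t=t!\bigwedge^tH$ for
$H\in\cA^{1,1}$. In particular $H^2=0$ if $\rank H\le1$.

\section{Secants through the identity}\label{Secants}

Up to signs, $\cA$ is the exterior algebra of $V^*\oplus V^*$, and $g$
is a symplectic form. The Lefschetz property of such forms yields the
following well-known cancellation law (see also \cite{Ku}).

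\begin{lemma}\label{cancel}
If $p+q+r\le m$, then multiplication by $g^r$ is injective on
$\cA^{p,q}$.
\end{lemma}

The other statements of this section have close relatives in
\cite{HH1} and \cite{Hu}. We prove them in the form in which they will
be used.

\begin{lemma}\label{span}
There exist finitely many $t$-dimensional subspaces $F_k\subset V$ and
elements $\Omega_k\in\cA^{t,t}$ such that
$\bigwedge^tH=\sum_k\det(H|F_k)\,\Omega_k$ for all symmetric forms
$H$.
\end{lemma}

\begin{proof}
Let $\Pi_F$ be the orthogonal projection of $\bigwedge^tV$ onto the
line $\bigwedge^tF$. Diagonalization of $H$ shows that $\bigwedge^tH$
lies in the span of the $\Pi_F$, and its scalar product with $\Pi_F$
is $\det(H|F)$. Choose a basis $(\Pi_{F_k})$ of this span, and let
$(\Omega_k)$ be the dual basis.
\end{proof}

In the rest of the section $H$ and $H^-$ are symmetric and positive
semidefinite.

\begin{lemma}\label{commute}
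If $t<m$ and $\bigwedge^tH+\bigwedge^tH^-=2\id$, then $H$ and $H^-$
are diagonal in a common orthonormal basis.
\end{lemma}

\begin{proof}
Since $\binom mt\ge3$, one of the summands has rank $>1$. So we may
assume $\rank H^->t$. Diagonalize $H$. Then $\bigwedge^tH^-$ is
diagonal, and $\bigwedge^t(DH^-D)=\bigwedge^tH^-$ for every diagonal
matrix $D$ with entries $\pm1$. A map of rank $>t$ is determined by
its $t$-th exterior power up to a root of unity
\cite[Proposition 4.1]{BC}. Comparison of traces gives $DH^-D=H^-$ for
all $D$, and so $H^-$ is diagonal.
\end{proof}

\begin{proposition}\label{normal}
Suppose that $2\le t\le m-2$ and $\bigwedge^tH+\bigwedge^tH^-=2\id$.
Then one of the summands is $0$, or, in a suitable orthonormal basis,
$H$ and $H^-$ are diagonal with entries $x',x,\dots,x$ and
$y',y,\dots,y$, where
$$
x,y>0,\qquad x^t+y^t=2,\qquad x^{t-1}x'+y^{t-1}y'=2.
$$
\end{proposition}

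\begin{proof}
Let $x_k$ and $y_k$ be the diagonal entries given by Lemma
\ref{commute}, and write $x_I$, $y_I$ for their products over $k\in
I$. Then $x_I+y_I=2$ if $\#I=t$. The claim is clear if all points
$(x_k,y_k)$ coincide. So let $(x_1,y_1)\ne(x_2,y_2)$.

For every $J\subset\{3,\dots,m\}$ with $\#J=t-1$ both points lie on
the line $x_JX+y_JY=2$. Hence $(x_J,y_J)\neq(0,0)$ does not depend on
$J$, and by symmetry we may assume $y_J\ne0$. Since $1\le t-1<m-2$, it
follows that $y_3=\dots=y_m=y>0$. If $x_J=0$, then a $t$-subset of
$\{3,\dots,m\}$ gives $y^t=2$, and $y_1=y_2=2/y^{t-1}=y$. In this case
$\bigwedge^tH=0$.

Otherwise $x_3=\dots=x_m=x>0$ and $x^t+y^t=2$. The line passes through
$(x,y)$, so that $(x_k,y_k)=(x,y)+c_k(y^{t-1},-x^{t-1})$ for $k=1,2$.
A $t$-set containing $1$ and $2$ yields $2+2c_1c_2(xy)^{t-2}=2$, and
therefore $c_1=0$ or $c_2=0$.
\end{proof}

\begin{corollary}\label{gap}
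Under the hypothesis of Proposition \ref{normal} one has
$$
H^t=g^{t-1}S,\qquad S=\xi g+N,\qquad 0\le\xi\le2,\quad \rank N\le1,
$$
with uniquely determined $\xi$ and $N$. The exchange of $H$ and $H^-$
replaces $\xi$ by $2-\xi$. If in addition
$\bigwedge^kH+\bigwedge^kH^-=2b\id$ with $1\le k\le m$ and $b\neq1$,
then $|\xi-1|$ is bounded below by a positive number depending only on
$b,k,t$.
\end{corollary}

\begin{proof}
If one summand is $0$, then $N=0$ and $\xi\in\{0,2\}$. Otherwise
$H=xg+(x'-x)\,e\otimes e$ with a unit vector $e$, and we take
$\xi=x^t$ and $N=tx^{t-1}(x'-x)\,e\otimes e$. By Lemma \ref{cancel},
$S$ is unique, and $\xi$ is its multiple eigenvalue. The additional
hypothesis gives $x^{k-1}x'+y^{k-1}y'=2b$. Hence $b$ is a convex
combination of $x^{k-t}$ and $y^{k-t}$, and both numbers tend to $1$
for $\xi\to1$.
\end{proof}

The plane spanned by $g^t$ and $(e\otimes e)g^{t-1}$ is contained in
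$X_t$. The second vector is not a $t$-th power. It is one of the
boundary points described in \cite[Theorem 1.1]{BC}. When $H^t$
approaches it, $H$ goes to infinity, whereas $S$ converges.

For the special values $1$ and $m-1$ we need the two equations
together.

\begin{proposition}\label{wells}
Let $0<b<1$. If $H+H^-=2\id$ and
$\bigwedge^{m-1}H+\bigwedge^{m-1}H^-=2b\id$, then every eigenvalue of
$H$ has multiplicity $\ge2$ and belongs to a finite set depending only
on $b$ and $m$.
\end{proposition}

\begin{proof}
Let $x_k$ be the eigenvalues of $H$, and $y_k=2-x_k$. They are not all
equal since $x_k^{m-1}+y_k^{m-1}\ge2$. Suppose that $x_k\ne x_l$, and
let $J$ be the complement of $\{k,l\}$. From
$x_kx_J+y_ky_J=x_lx_J+y_ly_J=2b$ we get $x_J=y_J=b$. If $x_1,x_2,x_3$
were distinct, then $x_2x_4\cdots x_m=b=x_3x_4\cdots x_m$, which is
impossible. So there are exactly two eigenvalues $x>x'$. With their
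multiplicities $p$, $q$ and $y=2-x$, $y'=2-x'$ we have
$$
x^{p-1}x'^{\,q-1}=y^{p-1}y'^{\,q-1}=b.
$$
If $p=1$ or $q=1$, this forces $b=1$. Thus $p,q\ge2$, and the first
equation means that $x=1+\tanh((q-1)r)$ and $x'=1-\tanh((p-1)r)$ for
some $r>0$. Then
$$
b^{-1}=\cosh^{p-1}((q-1)r)\,\cosh^{q-1}((p-1)r),
$$
and $r$ is determined by $b$, $p$, $q$.
\end{proof}

\section{Exterior powers of the Hessian}\label{Hessian}

A choice of orthonormal coordinates identifies $\RR^m\times\{1\}$ with
an open hemisphere. We call it a \emph{chart}, and denote the
restrictions of $h,h^-,h_0$ by $v,v^-,v_0$. By Aleksandrov's theorem
the convex functions $v$ and $v^-$ have Hessians $H$ and $H^-$ almost
everywhere. The Hessian $g$ of $v_0$ is smooth and positive definite,
and we use it as the scalar product at each point. The eigenvalues of
$H$ with respect to $g$ are then functions on the sphere that do not
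depend on the chart. The antipodal map exchanges $H$ and $H^-$.

We regard $\cA$-valued functions in a chart as differential forms,
with $d$ acting on the first factor in the sense of distributions.
Hessians of smooth functions are closed. Products of locally bounded
closed forms are closed, as one sees by mollification.

\begin{proposition}\label{closed}
Suppose that $\pi_t(K)=a\,\pi_t(K_0)$. Then
\begin{itemize}
\item[(1)] $H^t+(H^-)^t=2a\,g^t$ almost everywhere;
\item[(2)] $H^t$ is locally bounded and closed;
\item[(3)] for every $(m-t)$-tuple $\mathcal M$ of convex bodies
$$
S(K[t],\mathcal M)+S(-K[t],\mathcal M)=2a\,S(K_0[t],\mathcal M).
$$
\end{itemize}
\end{proposition}

\begin{proof}
An affine $t$-plane $\Pi$ in the chart spans a subspace
$U\subset\RR^n$ of dimension $t+1$. The brightness function of the
projection $K|U$ is $a$ times that of $K_0|U$, and it determines the
even part of the surface area measure of $K|U$ (see \cite[Section
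3.3]{Ga}). Up to a positive density that does not depend on the body,
this measure corresponds on $\Pi$ to the Monge--Amp\`ere measure of
$v|\Pi$. Hence
$$
\MA(v|\Pi)+\MA(v^-|\Pi)=2a\MA(v_0|\Pi).
$$
In particular $\MA(v|\Pi)$ is absolutely continuous. For almost all
$\Pi$ parallel to a given subspace $F$ its density is therefore
$\det(H|F)$, and this function is locally bounded. Fubini's theorem
and Lemma \ref{span}, applied with the standard scalar product of
$\RR^m$, give (1) and the boundedness in (2).

Let $v_\epsilon$ be the mollifications of $v$, with Hessians
$H_\epsilon$. On every $\Pi$ the measures $\MA(v_\epsilon|\Pi)$
converge weakly to $\MA(v|\Pi)$, and their masses are bounded in terms
of the Lipschitz constant of $v$. By dominated convergence
$\det(H_\epsilon|F)\to\det(H|F)$ as distributions on $\RR^m$. So
$H_\epsilon^t\to H^t$ by Lemma \ref{span}, and $H^t$ is closed.

In a chart, mixed area measures correspond to mixed Monge--Amp\`ere
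measures. For smooth functions the latter are given by the product of
the Hessians in $\cA^{m,m}$, and they are weakly continuous under
locally uniform convergence. Thus (3) follows from $H_\epsilon^t\to
H^t$ and (1) if the bodies in $\mathcal M$ are of class $C^\infty_+$,
and by approximation in general.
\end{proof}

We will use the following case of equality in the Aleksandrov--Fenchel
inequality \cite[Theorem 7.6.8]{Sch}. Let $\mathcal M$ be an
$(n-2)$-tuple of convex bodies that have a unique supporting
hyperplane at each boundary point. Then for convex bodies $K_1,K_2$
\begin{multline}\label{AF}
V(K_1,K_2,\mathcal M)^2=V(K_1,K_1,\mathcal M)\,V(K_2,K_2,\mathcal M)\\
\implies K_1\text{ and }K_2\text{ are homothetic}.
\end{multline}

\begin{corollary}\label{strict}
Suppose that $\pi_i(K)=a_i\pi_i(K_0)$ and $\pi_j(K)=a_j\pi_j(K_0)$,
$i<j$, and that $K$ is not homothetic to $K_0$. Then
$a_j^{1/j}<a_i^{1/i}$.
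\end{corollary}

\begin{proof}
Set $V_t=V(K[t],K_0[n-t])/V(K_0)$. Integration of $h_0$ against the
measures in Proposition \ref{closed}(3) gives $V_i=a_i$ and $V_j=a_j$.
The sequence $\log V_t$ is concave and starts with $\log V_0=0$. So
$a_j^{1/j}\le a_i^{1/i}$, and equality would imply $V_1^2=V_0V_2$.
This is excluded by \eqref{AF}.
\end{proof}

The next two lemmas forbid jumps of certain closed forms. The division
by $g$ in the first one is familiar from the proof of the Codazzi
equation for the Schouten tensor of a conformally flat metric. Here it
is iterated.

\begin{lemma}\label{calculus}
Let $m\ge4$, and let $S=\xi g+N$ be a locally bounded closed form in a
chart, where $\xi$ is measurable, $0\le\xi\le2$, and $\rank N\le1$.
Then $\phi(\xi)g+\phi'(\xi)N$ is closed for all $\phi\in C^1[0,2]$. If
$\xi$ omits an open interval, then its values lie almost everywhere on
the same side of it.
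\end{lemma}

\begin{proof}
Set $S_r=\xi^rg+r\xi^{r-1}N$ for $r\ge1$. Since $N^2=0$, one has
$S_rS=gS_{r+1}$. If $S_r$ is closed, then $g\,dS_{r+1}=0$. By Lemma
\ref{cancel}, multiplication by $g$ on $\cA^{2,1}$ has a left inverse
depending smoothly on the point. So $S_{r+1}$ is closed. This proves
the first claim for polynomials, and it extends to $C^1[0,2]$ by
approximation.

For the second claim choose $\phi=0$ to the left and $\phi=1$ to the
right of the interval, with $\phi'=0$ outside the interval. Then
$\phi(\xi)g$ is closed, and Lemma \ref{cancel} gives $d(\phi(\xi))=0$.
\end{proof}

\begin{lemma}\label{adjoint}
Let $C$ be a locally bounded field of symmetric matrices on $\RR^m$
with $\sum_i\partial_iC_{ij}=0$ for all $j$. Suppose that for every
compact set there exists $c>0$ such that $C=0$ or $C\ge c\id$ at
almost every point of it. Then $C=0$ almost everywhere or $C\neq0$
almost everywhere.
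\end{lemma}

\begin{proof}
We use the reverse H\"older inequality of Fabes and Stroock
\cite[Section 2]{FS}. Let $(a_{ij})$ be smooth and uniformly elliptic,
and let $w\ge0$ solve $\sum\partial_i\partial_j(a_{ij}w)=0$ on the
ball concentric with $B$ of four times the radius. Then
$$
\biggl(\frac1{|B|}\int_Bw^{m/(m-1)}\biggr)^{(m-1)/m}
\le\frac{c_1}{|B|}\int_Bw,
$$
where $c_1$ depends only on $m$ and the ellipticity.

Fix a ball $B_0$. Let $C_\epsilon$ be the sum of a mollification of
$C$ and $\epsilon\id$. The inequality applies to $w=\tr C_\epsilon$
and $(a_{ij})=C_\epsilon/w$ for all balls $B\subset B_0$, with $c_1$
independent of $\epsilon$ and $B$. So it holds for $w=\tr C$. Let
$\vartheta(B)$ be the fraction of $B$ on which $C\ne0$. We obtain
$\vartheta^{(m-1)/m}\le c_2\vartheta$, that is, $\vartheta=0$ or
$\vartheta\ge c_2^{-m}$. Since $\vartheta$ depends continuously on
$B$, the same alternative holds for all $B\subset B_0$. In the second
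case the zero set of $C$ has no density point in $B_0$.
\end{proof}

\section{Arbitrary convex bodies}\label{Arbitrary}

In the following three propositions we assume that $\pi_i(K)$ and
$\pi_j(K)$ are constant multiples of $\pi_i(K_0)$ and $\pi_j(K_0)$,
$i<j$. In each proof we suppose that $K$ is not homothetic to $K_0$.
We scale $K$ so that one of the two constants is $1$, and call the
other one $b$. By Corollary \ref{strict}, $b\neq1$, and $b<1$ if $b$
belongs to $j$.

\begin{proposition}\label{middle}
If $i$ or $j$ lies in $\{2,\dots,n-3\}$, then $K$ is homothetic to
$K_0$.
\end{proposition}

\begin{proof}
Let $t$ be this index, and normalize its constant to $1$. By
Proposition \ref{closed} and Corollary \ref{gap} we can write
$H^t=g^{t-1}S$ with $S=\xi g+N$ almost everywhere. By Lemma
\ref{cancel}, $S$ arises from $H^t$ by a linear map with smooth
coefficients. So it is measurable and locally bounded. Moreover
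$g^{t-1}dS=0$, and since $3+(t-1)\le m$, the same lemma shows that $S$
is closed.

The function $\xi$ omits a neighborhood of $1$. By Lemma
\ref{calculus} the sign of $\xi-1$ is constant almost everywhere in
each chart, and hence on the sphere. But $\xi-1$ is an odd function.
\end{proof}

\begin{proposition}\label{width}
If $(i,j)=(1,n-2)$, then $K$ is homothetic to $K_0$.
\end{proposition}

\begin{proof}
We normalize so that $h+h^-=2h_0$. Since $v$ and $2v_0-v$ are convex,
$v$ is locally of class $C^{1,1}$. Proposition \ref{wells} applies
almost everywhere. Let $\alpha$ be the largest number that is an
eigenvalue of $H$ on a subset of the sphere of positive measure. The
function $\alpha h_0-h$ has the Hessian $\alpha g-H\ge0$ in every
chart. So it is the support function of a compact convex set $M$.

Let $C$ be the cofactor matrix of $\alpha g-H$ in the coordinates of a
chart. It is divergence free since $\alpha v_0-v$ is locally
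$C^{1,1}$. Where $\alpha$ is an eigenvalue of $H$, it is a multiple
one, and $C=0$. Elsewhere $\alpha g-H\ge cg$ with a fixed $c>0$, since
only finitely many eigenvalues occur. By Lemma \ref{adjoint} and the
connectedness of the sphere, $C=0$ almost everywhere in all charts.

It follows that the surface area measure of $M$ vanishes. So $M$ lies
in a hyperplane and is a face of itself. Its support function is
differentiable outside the origin, and therefore $M$ is a point. This
means that $K$ is a translate of $\alpha K_0$.
\end{proof}

\begin{proposition}\label{four}
If $n=4$ and $(i,j)=(2,3)$, then $K$ is homothetic to $K_0$.
\end{proposition}

\begin{proof}
Normalize the constant of $\pi_2$ to $1$. We write the mixed area
measure as a product of three support functions, extended
multilinearly. For $f=h+h^-$ Proposition \ref{closed}(3) gives
$$
f^3=3f\bigl(h^2+(h^-)^2\bigr)-2\bigl(h^3+(h^-)^3\bigr)
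=6fh_0^2-4bh_0^3.
$$
The polynomial $z^3-6z+4b$ is positive at $0$ and negative at $b$. So
it has roots $z_3<0<z_2<b<z_1$, and
\begin{equation}\label{cubic}
(f-z_1h_0)(f-z_2h_0)(f-z_3h_0)=0.
\end{equation}
By Lemma \ref{commute} we can diagonalize $H$ and $H^-$ simultaneously
at almost every point. From $x_2x_3+y_2y_3=2$ and
$x_1x_2x_3+y_1y_2y_3=2b$ we get $x_1+y_1\ge b$. By symmetry
$H+H^-\ge bg$. The singular part of the distributional Hessian of
$v+v^-$ is positive semidefinite. Hence $f-bh_0$ is convex.

Consequently $f-z_2h_0$ and $f-z_3h_0$ are the support functions of
bodies $M_2$ and $M_3$ that have a positive multiple of $K_0$ as a
summand. Their supporting hyperplanes are therefore unique. With
$D=K+(-K)$, equation \eqref{cubic} reads
$S(D,M_2,M_3)=z_1S(K_0,M_2,M_3)$. We integrate $f$ and $h_0$ against
both sides and conclude from \eqref{AF} that $D$ is homothetic to
$K_0$. So $\pi_1(K)$ is a multiple of $\pi_1(K_0)$, and Proposition
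\ref{width} applies.
\end{proof}

A pair not covered by Proposition \ref{middle} is contained in
$\{1,n-2,n-1\}$. Thus we have proved:

\begin{theorem}\label{general}
Let $K$ be a convex body in $\RR^n$, $n\ge4$, and $K_0$ a centrally
symmetric body of class $C^\infty_+$. Let $1\le i<j\le n-1$,
$(i,j)\neq(1,n-1)$, and $(i,j)\ne(n-2,n-1)$ if $n\ge5$. If $\pi_i(K)$
and $\pi_j(K)$ are constant multiples of $\pi_i(K_0)$ and
$\pi_j(K_0)$, then $K$ and $K_0$ are homothetic.

In particular, any three proportional projection functions imply
homothety.
\end{theorem}

\section{The two highest projection functions}\label{Top}

In this section $K_0$ is the unit ball, and $K$ is of class $C^4_+$
with $\pi_{m-1}(K)=\pi_{m-1}(K_0)$ and $\pi_m(K)=b\,\pi_m(K_0)$. We
assume $b<1$ and will reach a contradiction. The strategy of examining
a point at which a radius of curvature is extremal goes back to
Hilbert's proof of Liebmann's theorem.

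We work on the unit sphere with its Levi-Civita connection, and
products are now compositions of endomorphisms. The tensors
$L=\nabla^2h+h\id$ and $L^-=\nabla^2h^-+h^-\id$ are positive definite
and of class $C^2$. They satisfy the Codazzi equation: their first
covariant derivatives are totally symmetric. With $P=\det L$ and
$Q=\det L^-$, Proposition \ref{closed}(1) says
\begin{equation}\label{system}
PL^{-1}+Q(L^-)^{-1}=2\id,\qquad P+Q=2b.
\end{equation}
We write $P=b(1+s)$, $Q=b(1-s)$ and $PL^{-1}=\id+T$. The eigenvalues
$\tau_k$ of $T$ lie in $(-1,1)$, and the corresponding eigenvalues of
$L$ and $L^-$ form the points
$$
p_k=(x_k,y_k)=\Bigl(b\,\frac{1+s}{1+\tau_k},\ b\,\frac{1-s}{1-\tau_k}\Bigr)
$$
on the hyperbola $P/x+Q/y=2$. Set $s=\tanh\sigma$ and
$\tau_k=\tanh\theta_k$.

\begin{lemma}\label{pointwise}
At every point of the sphere the following hold:
\begin{itemize}
\item[(1)] $\theta_1+\dots+\theta_m=(m-1)\sigma$;
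\item[(2)] $\min_k\tau_k<s<\max_k\tau_k$;
\item[(3)] if $\tau_j<s<\tau_1$ for all $j\ge2$, then
$$
\sum_{j\ge2}\frac{s-\tau_j}{\tau_1-\tau_j}>
\frac{\tau_1(1-s^2)}{2\tau_1-s-s\tau_1^2}.
$$
\end{itemize}
\end{lemma}

\begin{proof}
One has $\prod(1+\tau_k)=P^{m-1}$ and $\prod(1-\tau_k)=Q^{m-1}$. The
quotient of these equations gives (1). Set $\psi_k=\sigma-\theta_k$,
so that $\sum_k\psi_k=\sigma$. The product of the equations gives
$$
b^{m-1}\prod_k\cosh(\sigma-\psi_k)=\cosh^{m-1}\sigma .
$$
If (2) fails, then all $\psi_k$ are $\ge0$ or all are $\le0$, and
$(\psi_k)$ lies in the simplex whose vertices are $\sigma$ times the
unit vectors. The product on the left is log-convex and equals
$\cosh^{m-1}\sigma$ at the vertices. So $b\ge1$, a contradiction.

For (3) set $\rho=\theta_1-\sigma>0$ and
$$
\gamma(\psi)=\frac{\sinh\psi}{\sinh(\rho+\psi)}
=\cosh\rho-\sinh\rho\,\coth(\rho+\psi).
$$
Up to the common factor $\cosh\theta_1/\cosh\sigma$, the two sides in
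(3) are $\sum_{j\ge2}\gamma(\psi_j)$ and $\gamma(\theta_1)$. By (1),
$\theta_1$ is the sum of the $m-1\ge2$ positive numbers $\psi_j$. The
claim follows since $\gamma(0)=0$ and $\gamma$ is strictly concave on
$[0,\infty)$.
\end{proof}

Let $\Sigma\subset\RR^2$ be the compact set of all $p_k$, taken over
the whole sphere. It is symmetric in $x$ and $y$. We would like to
maximize $x+y$ on $\Sigma$, but the maximum may be attained at several
points. Therefore we use
$$
\ell_\kappa(x,y)=(1+\kappa)x+(1-\kappa)y,\qquad |\kappa|<1.
$$
The convex hull of $\Sigma$ has at most countably many edges. So there
is a sequence $\kappa_\nu\to0$ for which $\ell_{\kappa_\nu}$ has a
unique maximum point on $\Sigma$. Let it be $p_1$, taken at the point
$u_\nu$ of the sphere. Replacing $(\kappa_\nu,u_\nu)$ by
$(-\kappa_\nu,-u_\nu)$ if necessary, we may assume $\tau_1\ge s$.
After passage to a subsequence, $u_\nu$ converges to a point
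$u_\infty$ and each $\tau_k$ converges. We set $\kappa_\infty=0$.

One has $\ell_\kappa(p_k)=F_\kappa(s,\tau_k)$, where
$$
F_\kappa(s,\tau)=b(1+\kappa)\frac{1+s}{1+\tau}
+b(1-\kappa)\frac{1-s}{1-\tau}
$$
is strictly convex in $\tau$. In view of Lemma \ref{pointwise}(2) this
implies for all $\nu\le\infty$ that at $u_\nu$, with
$\kappa=\kappa_\nu$,
\begin{equation}\label{top}
\tau_1=\max_k\tau_k>s,\qquad \partial_\tau F_\kappa(s,\tau_1)>0,
\qquad F_\kappa(s,\tau_1)>F_\kappa(s,s)=2b.
\end{equation}
We define
$$
Z_\kappa=-\frac{(1-s^2)\,\partial_sF_\kappa(s,\tau_1)}
{(1-\tau_1^2)\,\partial_\tau F_\kappa(s,\tau_1)}.
$$
Since $F_0=2b(1-s\tau)/(1-\tau^2)$, the number $Z_0$ is the right hand
side in Lemma \ref{pointwise}(3). At $u_\infty$ its denominator is
positive by \eqref{top} and exceeds the numerator by
$(\tau_1-s)(1-s\tau_1)$. The last inequality in \eqref{top} becomes
$\tau_1(\tau_1-s)>0$. After the omission of finitely many $\nu$ we
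therefore have
\begin{equation}\label{open}
\tau_1>0,\qquad Z_{\kappa}<1,\qquad \tau_1-s\ge c
\end{equation}
at all $u_\nu$, with $c>0$ independent of $\nu$.

In the next two lemmas we fix $\nu<\infty$ and write $u=u_\nu$,
$\kappa=\kappa_\nu$, $\ell=\ell_\kappa$. Let $\bL=(L,L^-)$. The
Codazzi tensor $G=\ell(\bL)$ has the eigenvalues $\mu_k=\ell(p_k)$,
and $\mu_1(u)$ is their maximum over the sphere. We take components in
an orthonormal eigenbasis $e_1,\dots,e_m$ of $T$. Indices after the
first two denote covariant derivatives, as do indices of $P$.
Differentiation of \eqref{system} gives
\begin{equation}\label{first}
\lambda_{ij}(\bL_{ijl})=\delta_{ij}P_l\Bigl(\frac1{x_i}-\frac1{y_i}\Bigr),
\qquad
\lambda_{ij}(X,Y)=\frac{PX}{x_ix_j}+\frac{QY}{y_iy_j}.
\end{equation}
The kernel of $\lambda_{ij}$ is the direction of the chord through
$p_i$ and $p_j$, or of the tangent to the hyperbola if $p_i=p_j$.
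Hence $\lambda_{1j}$ and $\lambda_{ij}$ are linearly independent if
$p_i\ne p_1$. At $u$ the forms $\lambda_{1j}$ and $\ell$ are linearly
independent for all $j$, by \eqref{top} and the uniqueness of the
maximum point.

\begin{lemma}\label{simple}
The eigenvalue $\tau_1$ is simple at $u$.
\end{lemma}

\begin{proof}
Let $E=\{k:\tau_k=\tau_1\}$, and suppose that $\#E\ge2$. Greek indices
run over $E$. The maximality of $\mu_1$ gives $G_{\alpha\beta l}=0$
and $G_{\alpha\alpha ll}\le0$ for all $l$. Note also that $x_1\ne
y_1$.

For $\alpha\ne\beta$ both $\lambda_{11}$ and $\ell$ vanish on
$\bL_{\alpha\beta\beta}$. So $\bL_{\beta\beta\alpha}=0$, and
$P_\alpha=0$ by \eqref{first}. For $j\notin E$ both $\lambda_{1j}$ and
$\ell$ vanish on $\bL_{\alpha j\alpha}$, and we get $P_j=0$ in the
same way. Thus the right hand side of \eqref{first} is always $0$. It
follows that $\bL_{\alpha\beta l}=0$ for all $\alpha,\beta,l$. For
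$i,j\notin E$ the vector $\bL_{\alpha ij}$ is annihilated by
$\lambda_{1j}$ and $\lambda_{ij}$. So every first derivative of $\bL$
with an index in $E$ vanishes.

Now we differentiate \eqref{system} in the directions $e_l$ and then
$e_\alpha$. All products of first derivatives vanish, and we obtain
$$
\lambda_{ij}(\bL_{ijl\alpha})=
\delta_{ij}P_{l\alpha}\Bigl(\frac1{x_i}-\frac1{y_i}\Bigr).
$$
The tensor $\bL_{ijl\alpha}$ is symmetric in $i,j,l$. The choices
$(\alpha,\beta,\beta)$ and $(\beta,\beta,\alpha)$ for $(i,j,l)$, with
$\beta\neq\alpha$, give $P_{\alpha\alpha}=0$. By Lemma
\ref{pointwise}(2) there exists $j\notin E$, and the choices
$(j,j,\alpha)$ and $(\alpha,j,j)$ give $\bL_{jj\alpha\alpha}=0$. The
Ricci identity on the unit sphere yields
$$
G_{\alpha\alpha jj}=G_{jj\alpha\alpha}+\mu_1-\mu_j>0,
$$
a contradiction.
\end{proof}

So $e_1$ extends to a field $e$ of unit eigenvectors of class $C^2$
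near $u$. A dot will denote the derivative in the direction $e$. For
$j\ge2$ we set
\begin{gather*}
\delta=\tau_1-s,\qquad q=1-\tau_1^2,\qquad
\eta_j=\frac{\delta}{\tau_1-\tau_j}>0,\\
Z=\sum_{j\ge2}(1-\eta_j),\qquad
w=\frac{q\dot\sigma}{\delta},\qquad R=1-Z+\frac{2\tau_1\delta}{q}.
\end{gather*}
Then $\eta_j<1$ if and only if $\tau_j<s$, and $Z$ is the left hand
side in Lemma \ref{pointwise}(3). The functions $Z$ and $w$ are of
class $C^1$ near $u$.

\begin{lemma}\label{Riccati}
Near $u$ one has
$\dot\mu_1=w\,\delta\,\partial_\tau F_\kappa(s,\tau_1)\,(Z-Z_\kappa)$.
With $\Phi(\eta)=3\eta^2+2(R-1)\eta-R$ one has at $u$
\begin{equation}\label{ineq}
\eta_j(\eta_j-1)\bigl(\dot w+w^2\Phi(\eta_j)\bigr)\le-1,
\qquad j=2,\dots,m.
\end{equation}
\end{lemma}

\begin{proof}
Let $B=\nabla e$ and $B_{ij}=\langle\nabla_{e_i}e,e_j\rangle$ for
$i,j\ge2$. Differentiating $Le=x_1e$ and $L^-e=y_1e$ and using the
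Codazzi equation, we get $\bL_{ij1}=B_{ij}(p_1-p_j)$. Then
\eqref{first} with $l=1$ becomes
$$
\frac2q(\tau_1-\tau_i)(\tau_1-\tau_j)B_{ij}
=2\delta_{ij}\,\dot\sigma\,(\tau_j-s).
$$
So, near $u$, the restriction of $B$ to $e^\perp$ is a function of
$T$, with the eigenvalues
$$
\omega_j=w\,\eta_j(\eta_j-1).
$$

The $\tau_j$, $j\ge2$, need not be simple. By the derivative of an
eigenvalue of a function of $T$ we mean the corresponding diagonal
entry of its covariant derivative. These entries obey the chain rule.
From $1+\tau_j=P/x_j$ and $\dot x_j=\omega_j(x_1-x_j)$ we obtain
$$
\frac{\dot\tau_j}{1+\tau_j}
=\dot\sigma\bigl(1-s+(1-\tau_1)(\eta_j-1)\bigr)
=\dot\sigma\,\eta_j(1-\tau_j).
$$
Thus $\dot\theta_j=\dot\sigma\eta_j$, and Lemma \ref{pointwise}(1)
gives $\dot\tau_1=qZ\dot\sigma$. Together with $\dot
s=(1-s^2)\dot\sigma$ this proves the formula for $\dot\mu_1$.
Furthermore
$$
\frac{\dot\eta_j}{\eta_j}=\frac{\dot\sigma}{\delta}
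\bigl(qZ(1-\eta_j)+\eta_j^2(1-\tau_j^2)-(1-s^2)\bigr)
=w(\eta_j-1)(\eta_j+R),
$$
since $\eta_j^2(1-\tau_j^2)=q\eta_j^2+2\tau_1\delta\eta_j-\delta^2$
and $1-s^2=q+2\tau_1\delta-\delta^2$. It follows that the left hand
side of \eqref{ineq} is $\dot\omega_j+\omega_j^2$.

Let $W=\nabla_ee$. The Codazzi equation for $G$ gives
$$
(\mu_1\id-G)W=\grad\mu_1-\dot\mu_1e.
$$
The function $\mu_1$ has a maximum at $u$, and $\mu_1>\mu_j$ there.
Hence $W=0$ at $u$, and differentiation in the direction $e_j$ yields
$$
(\mu_1-\mu_j)\langle\nabla_{e_j}W,e_j\rangle
=\nabla^2\mu_1(e_j,e_j)\le0.
$$
On the other hand, the sphere has curvature $1$, and so at $u$
$$
\langle\nabla_{e_j}W,e_j\rangle
=\langle(\nabla_eB+B^2)e_j,e_j\rangle+1=\dot\omega_j+\omega_j^2+1.
$$
In the last step we have used that the part $\langle e,\cdot\,\rangle
W$ of $B$ contributes $\langle W,e_j\rangle^2=0$.
\end{proof}

We can now complete the proof of Theorem \ref{main}.

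\begin{theorem}\label{smooth}
Let $K\subset\RR^n$, $n\ge4$, be a convex body of class $C^4_+$. If
$\pi_{n-2}(K)$ and $\pi_{n-1}(K)$ are constant, then $K$ is a ball.
\end{theorem}

\begin{proof}
Otherwise, by Corollary \ref{strict}, a multiple of $K$ satisfies the
assumptions of this section. We claim that at every $u_\nu$,
$\nu<\infty$,
\begin{equation}\label{claim}
\eta_j<1\quad\text{for all }j\ge2\qquad\text{and}\qquad Z\le Z_\kappa.
\end{equation}
By \eqref{ineq} no $\eta_j$ equals $1$. By Lemma \ref{pointwise}(2)
there is an index $i$ with $\eta_i<1$, and \eqref{ineq} gives $\dot
w+w^2\Phi(\eta_i)>0$.

Suppose first that $w=0$. Then $\dot w>0$, and \eqref{ineq} shows
$\eta_j<1$ for all $j$. Moreover,
$$
0\ge\ddot\mu_1=\dot w\,\delta\,\partial_\tau F_\kappa(s,\tau_1)\,
(Z-Z_\kappa),
$$
and so $Z\le Z_\kappa$.

Now suppose that $w\ne0$. Since $\dot\mu_1=0$, one has $Z=Z_\kappa$,
and $R>0$ by \eqref{open}. If $\eta_j>1$ for some $j$, then
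$$
\Phi(\eta_j)-\Phi(\eta_i)
=(\eta_j-\eta_i)\bigl(3\eta_i+3\eta_j+2R-2\bigr)>0.
$$
So $\dot w+w^2\Phi(\eta_j)>0$, in contradiction to \eqref{ineq}. This
proves \eqref{claim}.

The numbers $w$ and $\dot w$ at $u_\nu$ are bounded independently of
$\nu$. In fact, $\delta\ge c$, the derivatives $\dot s$ and
$\dot\tau_1$ are components of $\nabla s$ and $\nabla T$, and
$\ddot\sigma=\nabla^2\sigma(e,e)$ since $W=0$. By compactness $q$ is
bounded away from $0$, and in view of \eqref{claim}, $R$ and
$\Phi(\eta_j)$ are bounded as well. Therefore \eqref{ineq} keeps
$1-\eta_j$ away from $0$. At the limit point $u_\infty$ we obtain
$\tau_j<s<\tau_1$ for all $j\ge2$, and $Z\le Z_0$. This contradicts
Lemma \ref{pointwise}(3).
\end{proof}

\begin{remark}
The results of this section use four derivatives of $h$ and the
constant curvature of the sphere. For $n\ge5$ we do not know whether
Theorem \ref{smooth} extends to all convex bodies, or from the ball to
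other bodies $K_0$, as it does for $n=4$.

For the pair $(1,n-1)$ one has $H^-=2g-H$, and only the scalar
equation $\det H+\det(2g-H)=2b\det g$ is left. Our arguments depend on
the equations being overdetermined, and they do not apply to it.
\end{remark}

\end{document}
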